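\documentclass{amsart}

\title{Existence, uniqueness and functoriality of minimally compactified Igusa stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref,tikz-cd}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\renewcommand\paragraph{\subsection{}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\af}{\mathbb{A}^{\infty}}
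\newcommand{\afp}{\mathbb{A}^{p,\infty}}
\newcommand{\gx}{(\mathsf{G},\mathsf{X})}
\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Ainf}{\mathbf{A}_{\mathrm{inf}}}
\newcommand{\Bdr}{\mathbf{B}_{\mathrm{dR}}^+}
\newcommand{\OB}{\mathscr{O}\mathbf{B}}

\begin{document}

\begin{abstract}
We show that the minimal compactification of any Shimura variety, taken at
infinite level at any prime $p$, is the pullback of a v-stack over $\Bun_G$.
This minimally compactified Igusa stack is unique and inherits the Baily--Borel
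stratification. It is functorial for all maps that are equivariant at $p$ and
respect Hodge--Tate periods, whether or not they come from morphisms of Shimura
data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a Shimura datum $\gx$ and a place $v\mid p$ of its reflex field
$\mathsf{E}$, and put $E=\mathsf{E}_v$ and $G=\mathsf{G}_{\qp}$. For a neat
compact open subgroup $K^p\subseteq\mathsf{G}(\afp)$, let
$\Sh_{K^p}\subseteq\Sh^*_{K^p}$ be the diamonds over $\Spd E$ obtained from the
Shimura variety and its minimal compactification by passing to infinite level at
$p$. Write $\Gr=\Gr_{G,\{\mu^{-1}\},E}$ for the target of the Hodge--Tate period
map. Scholze's fiber product conjecture \cite[Conjecture~1.1]{Zha23} predicts a
Cartesian square
\[ \begin{tikzcd}
  \Sh^*_{K^p} \arrow{r}{\pi_{\mathrm{HT}}} \arrow{d} & \Gr \arrow{d}{\mathrm{BL}} \\
  \Igs^*_{K^p} \arrow{r} & \Bun_{G,\{\mu^{-1}\}}
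\end{tikzcd} \]
in which $\Sh_{K^p}$ is the preimage of an open substack $\Igs_{K^p}$. Kim
\cite{Kim25} gave axioms for the open part at infinite tame level. We keep only
those of his axioms that concern $p$.

\begin{definition}\label{Def:Igusa}
A \textit{minimally compactified Igusa stack} of level $K^p$ is a v-stack
$\Igs^*_{K^p}$ with a Cartesian square as above, such that on
$\Igs^*_{K^p}\times_{\Bun_G}\Gr\cong\Sh^*_{K^p}$
\begin{itemize}
\item the action of $G(\qp)$ through the second factor is the Hecke action,
\item the absolute Frobenius $\phi$ of the first factor acts as the identity.
\end{itemize}
\end{definition}

Away from the boundary, the constructions of \cite{Zha23} and \cite{DvHKZ24} have
led to the following result.

\begin{theorem}[\cite{Kim25}, \cite{DvHKZ26}]\label{Thm:Known}
Igusa stacks for the open Shimura variety $\varprojlim_{K^p}\Sh_{K^p}$, with
their $\mathsf{G}(\afp)$-action, are unique and functorial for morphisms of
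Shimura data whenever they exist. If one exists for a datum, then one exists for
each subdatum. They exist for data of abelian type, in particular for tori.
\end{theorem}

Some abelian type cases are also treated in \cite{Sne26}, and some exceptional
ones in \cite{Par25}. Much less is known at the boundary. Zhang
\cite[Section~9]{Zha23} constructs $\Igs^*_{K^p}$ for PEL data of type A or C,
when $G$ is unramified and the boundary has codimension at least two. Under the
same hypotheses, Caraiani--Hamann--Zhang \cite{CHZ26} descend the Baily--Borel
stratification, extending the Siegel case in \cite[Appendix~A]{Kim25}. They note
that the compactification is not available even in Hodge type, and that this is
the main reason their work on intersection cohomology is confined to the PEL
case.

\subsection{Statement of main theorems}
We remove all hypotheses on the datum, the prime and the boundary.

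\begin{maintheorem}\label{Main:Existence}
For every $\gx$, $v$ and $K^p$, the Hodge--Tate period map extends to
$\Sh^*_{K^p}$, and a minimally compactified Igusa stack $\Igs^*_{K^p}$ exists. It
is unique up to unique isomorphism and proper over $\Bun_{G,\{\mu^{-1}\}}$. The
Hecke action of $\mathsf{G}(\afp)$ descends to the tower $(\Igs^*_{K^p})_{K^p}$.
\end{maintheorem}

Uniqueness is a special case of the next theorem. In contrast to
\cite[Theorem~B]{Kim25}, it asks neither for a morphism of Shimura data nor for
any equivariance away from $p$.

\begin{maintheorem}\label{Main:Functoriality}
Let $(\mathsf{G}',\mathsf{X}')$, $v'\mid p$ and $K'^p$ be a second set of data,
and let $i\colon G\to G'$ be a homomorphism over $\qp$ taking $\{\mu\}$ into
$\{\mu'\}$. Then every $i$-equivariant map
\[
  \iota\colon\Sh^*_{K^p}\to\Sh'^*_{K'^p}
\]
lying over $\Gr\to\Gr'$ is induced by a map $\Igs^*_{K^p}\to\Igs'^*_{K'^p}$ lying
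over $\Bun_G\to\Bun_{G'}$, which is unique up to unique isomorphism.
\end{maintheorem}

Morphisms of Shimura data give such maps $\iota$ by \cite[Section~12.3]{Pin90}.

\begin{maintheorem}\label{Main:Strata}
Let $\mathcal{Z}\subseteq\Sh^*_{K^p}$ be the preimage of a closed union of
Baily--Borel strata at some finite level. If $\mathcal{Z}$ is stable under
$G(\qp)$, then it is the preimage of a closed substack of $\Igs^*_{K^p}$.
\end{maintheorem}

In particular, the stratification by conjugacy classes of admissible parabolic
subgroups descends. The open stratum gives, in the limit over $K^p$, an Igusa
stack in the sense of \cite{Kim25}.

\begin{remark}
These theorems supply the Cartesian square, the Hecke action, the minimal
compactification and the functoriality required by
\cite[Conjecture~1.1]{Zha23}. We do not prove the remaining part of that
conjecture, which concerns integral models. Nor do we describe the boundary
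strata in terms of smaller Shimura data.
\end{remark}

\subsection{Outline of the proof}
Following Kim, we replace the stack by its descent datum
\[
  \Theta\colon\Sh^*_{K^p}\times_{\Bun_G}\Gr\to\Sh^*_{K^p}.
\]
Since the minimal compactification is the Proj of a ring of automorphic forms, it
is enough to construct $\Theta^*f$ for every form $f$. The logarithmic de Rham
comparison theorem prescribes the Taylor series of $\Theta^*f$ along the unit
section, even at the boundary. This gives uniqueness, functoriality and the
compatibility with strata. Existence becomes the problem of continuing the series
analytically.

Suppose the problem is solved over the basic locus. A Montel theorem then solves
it over the closure of that locus. The closure is usually small, but we show that
functions on any fiber of $\pi_{\mathrm{HT}}$ attain their maximum on it. A
Hahn--Banach argument over $\Ainf$ represents every other point of the fiber by a
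bounded functional on the closure, and applying this functional continues the
series at that point.

It remains to treat the basic locus. If $G$ is quasi-split, it gives rise to a
pro-finite \'etale cover of a $p$-adic period domain, which contains enough
rational curves to force the cover to be constant. One special point takes care
of the descent to $E$. The general case follows by restriction of scalars from a
totally real field and Kim's theorem on subdata. The only Igusa stacks whose
existence we assume are those of tori.

\subsection{Outline of paper}
Section~\ref{Sec:Prelim} collects facts on local Shimura varieties.
Section~\ref{Sec:Boundary} constructs the period map and the Taylor series on the
minimal compactification. The maximum principle is proved in
Section~\ref{Sec:Maximum} and applied in Section~\ref{Sec:Extension}. The basic
locus is the subject of Section~\ref{Sec:Basic}, and the main theorems are
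deduced in Section~\ref{Sec:Main}.

\subsection{Conventions and notations}
\begin{itemize}
\item Signs and the period map on the open Shimura variety are as in
\cite{Kim25}. We do not distinguish a locally profinite set, or an adic space,
from its v-sheaf.
\item The letter $C'$ denotes a complete algebraically closed nonarchimedean
field. Points and geometric points have rank one unless stated otherwise. Maps to
a separated v-sheaf, and sections of iterated extensions of vector bundles, are
determined by their values at such points.
\item An open subsheaf is \textit{wide} if it is stable under specialization.
Wide opens define the Berkovich topology on the set of points, which is compact
for a spatial diamond. Closures are taken in this topology. An open and partially
proper map sends wide opens to wide opens.
\item We write $\xi$ for a generator of the kernel of
$\theta\colon\Ainf\to\OO^+$.
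\end{itemize}

\section{Preliminaries}\label{Sec:Prelim}

\paragraph\label{Par:Setup}
Until Section~\ref{Sec:Main} we work over $k=\bar{\mathbb{F}}_p$. Fix $K^p$ and a
finite extension $L$ of $\breve{E}$ that splits $G$, and let $C$ be the completed
algebraic closure of $L$. Put $B=\Bun_{G,k}$ and $\Fl=\Gr_L$. The latter is a
flag variety, whose dimension we call $d$. For $K=K_pK^p$, let
$X_K\subseteq X_K^*$ be the Shimura variety and its minimal compactification over
$L$, and put
\[
  S=\varprojlim_{K_p}X_K^*.
\]
The \textit{interior} $\varprojlim X_K$ is dense in $S$.

\paragraph\label{Par:Local}
Let $y\colon T\to\Fl$ be a map from an affinoid perfectoid space, and let $\EE_y$
be the resulting $G$-bundle on the Fargues--Fontaine curve. Let $Y_T$ be the adic
space over $L$ with diamond $T\times_{\Spd k}\Spd L$, and let $\FF_T\to Y_T$ be
the bundle of flags of type $\mu$ in $\EE_y$. It classifies modifications of
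$\EE_y$. Put
\[
  M_T=T\times_B\Fl,\qquad M_{T,K_p}=M_T/K_p .
\]
Then $M_T$ is a $G(\qp)$-torsor over the wide open subset of $\FF_T$ on which the
modified bundle is geometrically trivial. So $M_{T,K_p}\to\FF_T$ is \'etale and
partially proper. By \cite[Proposition~9.9]{Kim25}, a vector bundle on
$M_{T,K_p}$ has the same analytic sections as v-sections. The map $M_T\to T$ is
partially proper. It is also open, being a profinite torsor followed by a
cohomologically smooth map \cite[Propositions~23.11 and~24.5]{Sch17}.

The point $y$ defines a \textit{base section} $e\colon T\to M_T$. Let $\Omega$ be
the determinant of the tautological subbundle $\Fil^1\ad\EE_y$ on $\FF_T$. The
rule $y\mapsto e^*\Omega$ is a $G(\qp)$-equivariant v-line bundle $\LL$ on $\Fl$,
and $\Omega=\pr_2^*\LL$ on $M_T$. Comparing the graded pieces of the two lattices
of a modification shows that $\LL$ is a Tate twist of the anticanonical bundle.
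We trivialize the twist over $C$, so that $\LL_C$ is very ample. We also fix a
continuous metric on $\LL$.

\paragraph\label{Par:Jets}
Let $\mathscr{I}$ be the ideal of the base section in $\FF_T$. The completion of
$\FF_T$ along it is locally $\Spf\Bdr(T)[[u_1,\dots,u_d]]$, with
$\mathscr{I}=(\xi,u_1,\dots,u_d)$. Hence
\[
  J_n^m(T)=H^0(\FF_T,\Omega^m/\mathscr{I}^n\Omega^m)
\]
is a $G(\qp)$-equivariant v-sheaf on $\Fl$ and an iterated extension of vector
bundles. Its pullback to a geometric point of $\Fl$ is a finite direct sum of
sheaves $\Bdr/\xi^r$. A section of $\Omega^m$ on $M_T$ that is fixed by some
$K_p$ has a \textit{jet} in $J_n^m(T)$, because $M_{T,K_p}\to\FF_T$ is \'etale.

\paragraph
For $b\in B(G,\{\mu^{-1}\})$, let $M_b=\Spd k\times_B\Fl$ be the local Shimura
variety. It is a $G(\qp)$-torsor over the admissible locus $Z_b$ in a flag
variety $\FF_b$ over $L$. If $y$ is a geometric point and $\EE_y\cong\EE_b$, then
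$M_{y,K_p}\cong Y_y\times_LM_{b,K_p}$. The next lemma isolates the continuation
argument of \cite[Sections~8 and~10]{Kim25}.

\begin{lemma}\label{Lem:Identity}
Let $y$ be a geometric point of $\Fl$, let $\mathscr{N}$ be a line bundle on
$\FF_y$, and let $V$ be a $G(\qp)$-set with open stabilizers. Let
$\delta\colon V\to H^0(M_y,\mathscr{N})$ be equivariant. If every $\delta(f)$
vanishes to infinite order at the base point, then $\delta=0$.
\end{lemma}

\begin{proof}
View $\delta(f)$ as a section on $Y_y\times_LM_{b,K_p}$. By equivariance it
vanishes to infinite order at all translates of the base point, and these form a
geometric fiber of $M_{b,K_p}\to Z_b$. The space $Z_b$ is geometrically connected
\cite[Theorem~1.1]{GL22}, so each component $M^0$ of $M_{b,K_p}$ surjects onto
it, see the proof of \cite[Lemma~8.12]{Kim25}. Thus $Y_y\times_LM^0$ contains a
translate of the base point.

Replacing $L$ by the field of constants of $M^0$, we may assume that $M^0$ is
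geometrically connected. The identity theorem for smooth rigid spaces shows that
$\delta(f)$ vanishes on the fiber of $Y_y\times_LM^0\to Y_y$ through this
translate. Dividing by a local equation and repeating, we see that it vanishes to
infinite order along that fiber. Now restrict to the product of an annulus in
$Y_y$ with an affinoid in $M^0$, and expand in a Schauder basis of the second
factor. The coefficients lie in a principal ideal domain and are divisible by all
powers of a prime element, so they vanish.
\end{proof}

For a point $w$ of a rigid space over $C'$, write $\tr(w)$ for the transcendence
degree of the residue field of $\mathscr{H}(w)$ over that of $C'$. The following
dimension count is of the kind found in \cite[Section~4.2]{CS17} and
\cite[Section~5]{CFS21}. We need it over every $C'\supseteq L$.

\begin{lemma}\label{Lem:Dimension}
\begin{enumerate}
\item Every point $w$ of $\Fl_{C'}$ with $\tr(w)=d$ is basic.
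\item If $G$ is quasi-split and $b$ is basic, then every point $w$ of
$\FF_{b,C'}$ with $\tr(w)\ge d-1$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the flag variety classifies modifications of a semistable bundle
$\EE$. Let $\EE_{b'}$ be the modification at $w$, and put
$r=\langle2\rho,\nu_{b'}\rangle$. We claim that $\tr(w)+r\le d$.

Let $\mathcal{S}$ be the space over $C'$ of modifications from $\EE$ to
$\EE_{b'}$ of the given type. It is a torsor under the locally profinite group
$\Aut(\EE)$ over an open subset of a flag variety of dimension $d$. So each of
its geometric points is defined over a field of residual transcendence degree at
most $d$. On the other hand, its geometric fiber over $w$ is $\Aut(\EE_{b'})$.
The identity component of this group is an iterated extension of positive
Banach--Colmez spaces of total degree $r$ \cite[Proposition~III.5.1]{FS21}. It is
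therefore an iterated fibration with $r$ affine lines and some $\qp$-vector
spaces as fibers. Choosing a Gauss point in each line in turn, we get a point of
$\mathcal{S}$ all of whose fields of definition have residual transcendence
degree at least $\tr(w)+r$. This proves the claim, and (1) follows.

In (2) we have $\kappa(b')=0$, and it suffices to show that $r\ge2$ if $b'$ is
not basic. Let $M$ be the standard Levi subgroup centralizing $\nu_{b'}$. The
invariant $\kappa_M(b')$ dies in $\pi_1(G)_{\Gal}$, so it has the form
$\sum n_\alpha\alpha^\vee$ with $n_\alpha\in\mathbb{Z}$, where $\alpha$ runs over
representatives of the Galois orbits of simple roots outside $M$. As $\nu_{b'}$
is dominant and noncentral, the $n_\alpha$ are nonnegative and not all zero.
Hence
\[
  r=\sum n_\alpha\langle2\rho-2\rho_M,\alpha^\vee\rangle\ge2\sum n_\alpha\ge2.
  \qedhere
\]
\end{proof}

\paragraph\label{Par:Uniformization}
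Let $\pi\colon U\to\Fl$ be a $G(\qp)$-equivariant map of v-sheaves. A
\textit{uniformization} of $U$ is a map $\Theta\colon U\times_B\Fl\to U$ such that
\begin{gather*}
  \pi\Theta(x,y)=y,\qquad \Theta(x,\pi x)=x,\qquad
  \Theta(\Theta(x,y),y')=\Theta(x,y'),\\
  \Theta(gx,hy)=h\Theta(x,y)\quad\text{for }g,h\in G(\qp).
\end{gather*}
Here the isomorphisms of $G$-bundles are suppressed from the notation. A
\textit{uniformization over $E$} is defined in the same way, with $\Gr\to\Bun_G$
in place of $\Fl\to B$ and the further axiom $\Theta(\phi x,y)=\Theta(x,y)$.

By \cite[Propositions~5.9, 5.13 and~5.14]{Kim25}, stacks as in
Definition~\ref{Def:Igusa} correspond to uniformizations of $\Sh^*_{K^p}$ over
$E$. Moreover, a map $\iota$ as in Theorem~\ref{Main:Functoriality} descends if
and only if it commutes with the uniformizations, and the descent is then unique
up to unique isomorphism. These statements are made there for open subsheaves of
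a Shimura variety. Their proofs use only that $\Gr\to\Bun_{G,\{\mu^{-1}\}}$ is a
v-cover, and they apply to any $U$.

\section{Periods and jets at the boundary}\label{Sec:Boundary}

In this section we extend the period map to $S$ and attach a formal Taylor series
to every automorphic form. For earlier constructions of the extension, see
\cite{Sch15}, \cite{BP21}, \cite{HJ23} and, for large $p$, \cite{Nat26}.

\paragraph\label{Par:Toroidal}
Choose a smooth projective toroidal compactification $X_K^\tor$ whose boundary
has normal crossings. Let $S^\tor$ be the limit of its normalizations in the
Shimura varieties of deeper level at $p$. A representation $V$ of
$G^{\mathrm{ad}}$ gives a Kummer \'etale local system $V_{\mathrm{et}}$ and a
filtered bundle with logarithmic connection $V_\dR$ on $X_K^\tor$. Let
$\mathfrak{g}$ be the adjoint representation of $G^{\mathrm{ad}}$. We use the
following facts from \cite[Sections~2.3, 3.2 and Theorem~5.3.1]{DLLZ23}, see also
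\cite[Section~4.4]{BP21} and \cite[Sections~4 and~5.1]{RC22}.
\begin{enumerate}
\item On the pro-Kummer-\'etale site there are filtered horizontal isomorphisms
$V_{\mathrm{et}}\otimes\OB_{\dR,\log}\cong V_\dR\otimes\OB_{\dR,\log}$,
compatible with tensor products.
\item Locally $\OB^+_{\dR,\log}=\Bdr[[u_1,\dots,u_d]]$, and logarithmic
coordinates $t_1,\dots,t_d$ map to $[t_j^\flat]\exp(u_j)$.
\item The lattices $\mathbb{M}_0=(V_\dR\otimes\OB^+_{\dR,\log})^{\nabla=0}$ define
a $K_p$-equivariant extension $\pi^\tor\colon S^\tor\to\Fl$ of the period map. The
flag that it induces on $\mathbb{M}_0/\xi=V_\dR\otimes\hat{\OO}$ is the Hodge
filtration.
\item The Kodaira--Spencer map from the logarithmic tangent bundle to
$\mathfrak{g}_\dR/\Fil^0$ is an isomorphism.
\end{enumerate}
Thus $\omega=\det\Fil^1\mathfrak{g}_\dR$ is the logarithmic canonical bundle, and
its pullback to $S^\tor$ is $(\pi^\tor)^*\LL$. It descends to an ample line bundle
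$\omega$ on $X_K^*$ \cite[Proposition~3.4]{Mum77}. We call the elements of the
smooth $G(\qp)$-representations
\[
  \mathcal{A}_m=\varinjlim_{K_p}H^0(X_K^*,\omega^m)
\]
\textit{forms}. They separate the geometric points of $S$ over $L$.

\paragraph\label{Par:Fibers}
The map $S^\tor\to S$ is a v-cover. Since $X_K^*$ is normal, its fiber $\Phi$
over a $C'$-point is a cofiltered limit of connected proper varieties. On each of
these, and hence on $\Phi$, the sections of $\OO^+/p^n$ are almost constant. This
is the primitive comparison theorem \cite[Theorem~5.1]{Sch13} in degree zero,
applied to resolutions of the components. So $H^0(\Phi,\hat{\OO})=C'$, and by
d\'evissage all sections of $\Bdr/\xi^r$ on $\Phi$ are constant.

\begin{proposition}\label{Prop:Period}
The period map extends uniquely to a $G(\qp)$-equivariant proper map
$\pi\colon S\to\Fl$, and $\pi^*\LL\cong\omega$ equivariantly. The preimage
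$S^\bas$ of the basic locus lies in the interior.
\end{proposition}

\begin{proof}
The bundle $(\pi^\tor)^*\LL\cong\omega$ is trivial on $\Phi$. The sections of
$\LL_C$ therefore restrict to constants, and $\pi^\tor$ is constant on $\Phi$.
Hence $\pi^\tor$ descends to $S$, and so does the isomorphism of line bundles.
Uniqueness and equivariance follow from the density of the interior. The map is
proper because $S$ is a limit of proper spaces.

Let $x$ be a geometric point of $S^\tor$ over the boundary. Local monodromy gives
an element $\gamma\in K_p$ that fixes $x$ and is nontrivial in
$G^{\mathrm{ad}}(\qp)$. It acts nontrivially on $\ad\EE_{\pi(x)}$. It acts
trivially on the fiber of this bundle at $\xi=0$, since that fiber is pulled back
from the bundle $\mathfrak{g}_\dR$ on $X_K^\tor$. An automorphism of a trivial
bundle on the curve is determined by one fiber. So $\ad\EE_{\pi(x)}$ is not
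trivial, and $\pi(x)$ is not basic.
\end{proof}

\paragraph\label{Par:Taylor}
Let $T$ be a log affinoid perfectoid object over $S^\tor$. By (2) we have
\[
  \mathbb{M}_0\otimes\OB^+_{\dR,\log}=V_\dR\otimes\OB^+_{\dR,\log}.
\]
The Hodge filtration on the right thus defines a $\Bdr(T)$-linear map from
$\Spf\OB^+_{\dR,\log}(T)$ to the completion of $\FF_T$ along the base section.
Its derivative modulo $\xi$ is the Kodaira--Spencer map, so it is an isomorphism.
It pulls $\Omega$ back to $\omega$, and we obtain
\begin{equation}\label{Eq:Jets}
  J_n^m(T)\cong(\omega^m\otimes\OB^+_{\dR,\log}/\Fil^n)(T).
\end{equation}

For $f\in H^0(X_K^*,\omega^m)$, the elements $f\otimes1$ give compatible sections
of $J_n^m$ over all such $T$. These $T$ form a v-cover of $S^\tor$, and their
saturated fiber products surject onto their fiber products as diamonds. We get a
section on $S^\tor$, which by \ref{Par:Jets} and \ref{Par:Fibers} descends to
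\[
  j_n(f)\in H^0(S,J_n^m).
\]
It is $K_p$-invariant, linear and multiplicative in $f$, and $j_1(f)=f$. By
density of the interior, it depends neither on $K_p$ nor on $X_K^\tor$.

\begin{lemma}\label{Lem:JetsVanish}
If $f$ vanishes on the Baily--Borel stratum containing the image of a geometric
point $x$ of $S$, then $j_n(f)(x)=0$ for all $n$.
\end{lemma}

\begin{proof}
Lift $x$ to $S^\tor$, and let $t_1,\dots,t_r$ be the boundary coordinates that
vanish there. The toroidal stratum through this point maps into the Baily--Borel
stratum, so $f$ lies locally in $(t_1,\dots,t_r)$. For $j\le r$, the element
$[t_j^\flat]\exp(u_j)$ specializes to zero at $x$.
\end{proof}

The next proposition is a relative form of the Galois invariance argument in
\cite[Lemma~10.7]{Kim25}.

\begin{proposition}\label{Prop:Rigidity}
Let $\Theta$ be a uniformization of a $G(\qp)$-stable open subsheaf $U$ of the
interior of $S$.
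\begin{enumerate}
\item For every form $f$, the jets of $\Theta^*f$ are the $j_n(f)$.
\item Let $S'$ belong to a second Shimura datum, let $i\colon G\to G'$ be as in
Theorem~\ref{Main:Functoriality}, and let $\Theta'$ be a uniformization of a
$G'(\qp)$-stable open subsheaf $U'\subseteq S'$. Then every $i$-equivariant map
$\iota\colon U\to U'$ over $\Fl\to\Fl'$ satisfies
$\iota\circ\Theta=\Theta'\circ(\iota\times i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U_K\subseteq X_K$ be the image of $U$, and let $\mathscr{N}$ be a line
bundle on $U_K$. By \eqref{Eq:Jets}, a $K_p$-invariant section of
$\mathscr{N}\otimes\mathscr{I}^n/\mathscr{I}^{n+1}$ on $U$ is a section of
$\mathscr{N}\otimes\mathrm{gr}^n\OB_\dR^+$ on $U_{K,\mathrm{proet}}$. For $n\ge1$
every such section vanishes, by \cite[Proposition~6.16]{Sch13}.

(1) If $f$ has level $K_p$, the jets of $\Theta^*f$ are $K_p$-invariant sections
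of the $J_n^m$ on $U$. They agree with $j_n(f)$ for $n=1$ because
$\Theta(x,\pi x)=x$. The vanishing above gives agreement for all $n$ by induction.

(2) For $f'\in\mathcal{A}'_m$ put
\[
  \delta(f')=(\iota\circ\Theta)^*f'-(\Theta'\circ(\iota\times i))^*f'.
\]
On each $M_T$ this is a section of the pullback of $\Omega'^m$ along
$\FF_T\to\FF'_T$. It vanishes on the base section and depends
$G(\qp)$-equivariantly on $f'$. Choose $K_p$ mapping into the level $K'_p$ of
$f'$. Then $\iota$ induces a map of rigid spaces $U_K\to X'^*_{K'}$, and we let
$\mathscr{N}$ be the pullback of $\omega'^m$. The same induction shows that
$\delta(f')$ vanishes to infinite order along the base section. By
Lemma~\ref{Lem:Identity} we have $\delta=0$, and forms separate points.
\end{proof}

\section{Interlude: a maximum principle}\label{Sec:Maximum}

We show that functions on a fiber of $\pi$ are controlled by their values on the
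closure of $S^\bas$. We begin with a lifting lemma, based on the familiar device
of raising sections to $p$-th powers, cf.\ \cite{Kee99}.

\begin{lemma}\label{Lem:Lift}
Let $\mathfrak{L}$ be a line bundle on a flat projective
$\mathcal{O}_{C'}$-scheme $\mathfrak{X}$. Assume that $\mathfrak{L}$ is nef on the
special fiber, and that a positive power of its generic fiber extends to an ample
line bundle $\mathfrak{A}$ on $\mathfrak{X}$. If $\sigma$ is a section of a
positive power of $\mathfrak{L}$ on the reduced special fiber, then
$\sigma^{p^a}$ lifts to $\mathfrak{X}$ for all large $a$.
\end{lemma}

\begin{proof}
By Fujita's vanishing theorem \cite{Fuj83}, after replacing $\mathfrak{A}$ by a
power, the bundles $\mathfrak{A}\otimes\mathfrak{L}^m$ with $m\ge0$ have no higher
cohomology on the special fiber, and hence none on $\mathfrak{X}$. Say
$\mathfrak{A}$ and $\mathfrak{L}^{m_0}$ agree generically. Multiplication by some
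$p^c$ on $\mathfrak{L}^{m_0}$ factors through $\mathfrak{A}$, so $p^c$ kills
$H^1(\mathfrak{X},\mathfrak{L}^m)$ for all $m\ge m_0$.

Local lifts of $\sigma$ modulo $p^{c+1}$ differ by nilpotent sections, so their
$p^a$-th powers glue for large $a$. The obstruction to lifting the reduction
modulo $p$ of the glued section is $p^c$ times a class in $H^1$. It therefore
vanishes.
\end{proof}

Let $\varpi\in C'$ be a pseudo-uniformizer. A section $h$ of $\OO^+/\varpi$ has a
continuous absolute value $|h|$ with values in $[|\varpi|,1]$. Recall that
sections of $\OO^+/\varpi$ commute with cofiltered limits of spatial diamonds,
and that on a rigid space they can be computed on the \'etale site.

\begin{proposition}\label{Prop:Affinoid}
Let $s_0,\dots,s_N\in H^0(\Fl_{C'},\LL^m)$, with $m\ge1$, have no common zero.
Use the metric for which $\max_j\|s_j\|=1$, and put
$D=\{|s_j|\le|s_0|\text{ for all }j\}$.
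\begin{enumerate}
\item There are a power $q$ of $p$ and elements
$f_j\in\mathcal{A}_{mq}\otimes_LC'$ such that $\sup\|f_j-\pi^*s_j^q\|<1$.
\item If $\pi^{-1}(D)$ is nonempty and $h\in H^0(\pi^{-1}(D),\OO^+/\varpi)$, then
$|h|$ attains its maximum at a basic point.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By the Ax--Sen--Tate theorem, the value of $\pi^*s_j$ at a point of $S_{C'}$
is defined over the completed union of the residue fields at finite level. So the
$\pi^*s_j$ can be approximated locally by sections of $\omega^m$ of finite level.
By compactness, there are a level $K$ and a finite affinoid cover of $X^*_{K,C'}$
on whose members they are approximated with error less than $1$.

Take the closure of $X^*_{K,C'}$ in the embedding given by a power of $\omega^m$.
On a suitable admissible blow-up $\mathfrak{X}$ of this model, the local
approximations generate a line bundle $\mathfrak{L}$ that extends $\omega^m$ and
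induces the given metric. Their reductions glue to sections $\sigma_j$ that
generate $\mathfrak{L}$ on the reduced special fiber. Lemma~\ref{Lem:Lift} applies
and gives lifts $f_j$ of $\sigma_j^q$.

(2) The $f_j$ have no common zero and $\omega$ is ample, so they define a finite
map $X^*_{K,C'}\to\mathbb{P}^N$. Hence $U=\{|f_j|\le|f_0|\text{ for all }j\}$ is
an affinoid of pure dimension $d$, finite over the unit polydisc. Its preimage in
$S_{C'}$ is $\pi^{-1}(D)$. The reduction of $U$ has pure dimension $d$ and is
finite over $\mathbb{A}^N$, see \cite[Section~6.3]{BGR84}. So at a Shilov point
of $U$, the reductions of the $f_j/f_0$ generate a field of transcendence degree
$d$. They are also the reductions of the $\pi^*(s_j/s_0)^q$. By
Lemma~\ref{Lem:Dimension}(1), every point of $S_{C'}$ over a Shilov point of $U$
is basic. All of this persists when $K_p$ shrinks.

We may thus assume that $h$ is an \'etale section on $U$, and must show that $|h|$
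is maximal at a Shilov point. We may assume that $\max|h|>|\varpi|$ and then,
rescaling $h$ and $\varpi$, that $\max|h|=1$. Near each point of $U$, the section
$h$ is represented up to a topologically nilpotent error by a function on a
finite \'etale cover. The norm of this function represents a power of $h$. After
replacing $h$ by a power and blowing up $\mathfrak{X}$, we therefore get a
nonzero function $\bar h$ on the open subset $\{\sigma_0\ne0\}$ of the reduced
special fiber.

For large $n$ the section $\sigma_0^n\bar h$ extends to the whole reduced special
fiber. By Lemma~\ref{Lem:Lift}, a power $\sigma_0^{qn'}\bar h^{n''}$ of it lifts
to a section $f$. The function $f/f_0^{n'}$ on $U$ has absolute value at most
$1$, with equality exactly where $|h|=1$. It attains its maximum at a Shilov
point.
\end{proof}

For a geometric point $y\in\Fl(C')$, let $S_y$ be the fiber of $\pi$. Let
$\partial_y$ be the set of points of $S_y$ whose image in $S$ lies in the closure
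of $S^\bas$.

\begin{corollary}\label{Cor:Maximum}
If $S_y$ is nonempty and $h\in H^0(S_y,\OO^+/\varpi)$, then $|h|$ attains its
maximum on $\partial_y$.
\end{corollary}

\begin{proof}
The point $y$ is the intersection of a decreasing sequence of rational domains
$D_n$ as above, and $h$ extends to $\pi^{-1}(D_n)$ for large $n$. Choose basic
points $x_n\in\pi^{-1}(D_n)$ at which $|h|$ is maximal. A cluster point of the
$x_n$ lies in $\partial_y$, and there $|h|\ge\max_{S_y}|h|$.
\end{proof}

\begin{corollary}\label{Cor:Density}
Let $W\to\Fl$ be a universally open and partially proper map of small v-sheaves.
\begin{enumerate}
\item Fix any map $W\to\Spd\qp$, and a line bundle on $W$ for the corresponding
untilt, with a continuous metric. If a section $h$ of its pullback to
$S\times_\Fl W$ satisfies $\|h\|\le r$ over $S^\bas$, then $\|h\|\le r$ everywhere.
\item Let $S'$ belong to a second Shimura datum. Two maps $S\times_\Fl W\to S'$
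that lie over the same map $W\to\Fl'$ and agree over $S^\bas$ are equal.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The image of $\{\|h\|>r\}$ in $S$ is wide open and misses $S^\bas$, so it
misses the closure of $S^\bas$. Let $w$ be a geometric point of $W$ with image
$y$. Over $w$, the section $h$ is a function on $S_y$, valued in the untilt given
by $w$. The sheaves $\OO^+$ of two untilts agree modulo suitable
pseudo-uniformizers. After rescaling $h$, Corollary~\ref{Cor:Maximum} therefore
shows that its maximum is attained on $\partial_y$, where it is at most $r$.

(2) Apply (1) with $r=0$ to the difference of the two pullbacks of a form on $S'$.
\end{proof}

\section{Extension from the basic locus}\label{Sec:Extension}

Throughout this section we assume that $S^\bas$ has a uniformization
$\Theta^\bas$. We extend it to $S$.

\begin{definition}
Let $T\to S$ be a map from an affinoid perfectoid space. A \textit{continuation}
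over $T$ is a family of $G(\qp)$-equivariant maps
$c\colon\mathcal{A}_m\to H^0(M_T,\Omega^m)$ such that, for every form $f$,
\begin{enumerate}
\item the jets of $c(f)$ are the $j_n(f)|_T$,
\item $\sup_{M_T}\|c(f)\|\le\sup_S\|f\|$, for the metrics pulled back from $\LL$.
\end{enumerate}
\end{definition}

By Lemma~\ref{Lem:Identity}, a continuation is unique and is a homomorphism of
graded $L$-algebras. Continuations therefore satisfy v-descent. In particular,
existence at a geometric point depends only on the underlying point of $S$. For a
point of higher rank it depends only on the rank one generalization, as the rings
of functions involved are the same. By Proposition~\ref{Prop:Rigidity}(1),
pullback along $\Theta^\bas$ is a continuation at every basic point.

\paragraph
Given geometric points $x_i=\Spa(C_i,C_i^+)$ over $L$, of any rank, their
\textit{product} is $T=\Spa(R^+[1/p],R^+)$ with $R^+=\prod_iC_i^+$. Each $x_i$ is
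open and closed in $T$, every nonempty wide open subset of $T$ contains some
$x_i$, and $\Ainf(T)=\prod_i\Ainf(x_i)$. If the $x_i$ map to a spatial diamond,
then after enlarging the $C_i$ these maps extend to $T$. Indeed, it suffices to
lift them to an affinoid perfectoid v-cover.

\begin{lemma}\label{Lem:Montel}
Let $T\to S$ be a map from a product of points $x_i$. If each $x_i$ has a
continuation $c_i$, then $T$ has a continuation.
\end{lemma}

\begin{proof}
Let $f$ be a form of level $K_p$. By a \textit{chart} we mean an affinoid
$U=\Spa(A,A^+)$, \'etale over $M_{T,K_p}$, with elements $u_1,\dots,u_r\in A$ such
that the $p$-adic completion of the polynomial ring $\Ainf(T)[u_1,\dots,u_r]$ maps
onto a ring of definition $A_0$ with integral closure $A^+$. Put
\[
  U^-=\bigcup_n\{|u_j^n|\le|p|\text{ for all }j\}.
\]
The map $U^-\to T$ is open and partially proper.

We claim that the $U^-$ cover $M_{T,K_p}$. Given a point $w$, start with an
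annulus in $Y_T$ that has the image of $w$ in its interior. It has generators of
the required kind, all of absolute value less than $1$ at $w$: a uniformizer of
$L$ and two elements of the form $p^a/[p^\flat]^b$ and $[p^\flat]^{b'}/p^{a'}$.
The existence of such generators is preserved by three operations:
\begin{itemize}
\item adjoining a variable whose value at $w$ has absolute value less than $1$,
\item passing to $\{|g|\le1\}$ or $\{|g|\ge1\}$, if the inequality is strict at $w$,
\item passing to a finite \'etale cover, where we add module generators multiplied
by a large power of $p$.
\end{itemize}
Local rings for the Berkovich topology are henselian. So these operations suffice
to trivialize the $G$-bundle, to reach an open cell of $\FF_T$ containing the
image of $w$, and to lift along the \'etale partially proper map
$M_{T,K_p}\to\FF_T$. This proves the claim. We may also assume that $\Omega$ is
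trivial on each chart.

On a chart, the $c_i(f)$ are functions on the open and closed subsets
$U\times_Tx_i$, bounded independently of $i$. The ring $A$ is uniform. So there
is an integer $a$, independent of $i$, such that
\[
  p^ac_i(f)=\sum_\alpha b_{i,\alpha}u^\alpha,\qquad b_{i,\alpha}\in\Ainf(x_i).
\]
Put $b_\alpha=(b_{i,\alpha})_i\in\Ainf(T)$. The series
$p^{-a}\sum_\alpha b_\alpha u^\alpha$ converges on $U^-$ and restricts to $c_i(f)$
over each $x_i$.

The fibers over the $x_i$ are dense in any space that is open and partially proper
over $T$. Hence the sections just constructed glue to a section $c(f)$ on
$M_{T,K_p}$. For the same reason, equivariance, the bound and the equality of jets
pass from the $c_i$ to $c$.
\end{proof}

The next lemma plays the role of a representing measure.

\begin{lemma}\label{Lem:Functional}
Let $C'$ be spherically complete, let $y\in\Fl(C')$ and $x\in S_y(C')$, and put
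$\Lambda=\Ainf(y)$. Let $T\to S_y$ be a map from an affinoid perfectoid space whose
image contains $\partial_y$. Then there is a $\Lambda$-linear map
$\lambda\colon\Ainf(T)\to\Lambda$ such that
\[
  \lambda(h|_T)=h(x)\qquad\text{for all $r$ and all }h\in H^0(S_y,\Bdr/\xi^r).
\]
\end{lemma}

\begin{proof}
Consider the sheaf $\mathbb{E}=\varinjlim_{n,r}\Ainf/(p^n,\xi^r)$, whose transition
maps are multiplication by $p$ and by $\xi$. Its subsheaf killed by $p^n$ and
$\xi^r$ is $\Ainf/(p^n,\xi^r)$. The module $\mathbb{E}(x)$ is $\xi$-divisible. Its
$\xi$-torsion $C'/\mathcal{O}_{C'}$ is an injective $\mathcal{O}_{C'}$-module, by
Baer's criterion and spherical completeness. So
$\operatorname{Ext}^1_\Lambda(Q,\mathbb{E}(x))=0$ if $Q$ is killed by $\xi$.
Filtering by the kernels of the $\xi^r$, we get the same for every $\xi$-power
torsion module $Q$.

Let $\mathcal{K}$ be the kernel of $\mathbb{E}(S_y)\to\mathbb{E}(T)$. An element of
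$\mathcal{K}$ killed by $\xi$ is a section of some $\OO^+/p^n$ vanishing on
$\partial_y$. By Corollary~\ref{Cor:Maximum}, it is killed by $[\epsilon]$ for all
$\epsilon$ in the maximal ideal of $\mathcal{O}_{C'^\flat}$. Induction on the power
of $\xi$ gives the same for all of $\mathcal{K}$. The module $\mathbb{E}(x)$ has no
nonzero element with this property, because $C'/\mathcal{O}_{C'}$ has none.

Thus evaluation at $x$ kills $\mathcal{K}$, and by the first paragraph it extends
to a $\Lambda$-linear map $\mathbb{E}(T)\to\mathbb{E}(x)$. This map induces
compatible maps $\Ainf(T)/(p^n,\xi^r)\to\Lambda/(p^n,\xi^r)$, and we let $\lambda$
be their limit. Since $S_y$ is quasi-compact, a $p$-power multiple of $h$ is a
section of $\Ainf/\xi^r$. For such a section the required formula holds modulo
every $p^n$.
\end{proof}

\begin{proposition}\label{Prop:Continuation}
A continuation exists over every $T\to S$.
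\end{proposition}

\begin{proof}
Apply Lemma~\ref{Lem:Montel} to the product of all basic points. Its image in $S$
is compact, so every point in the closure of $S^\bas$ has a continuation.

Now let $x\in S(C')$ be arbitrary, with $C'$ spherically complete, and put
$y=\pi(x)$. Let $T\to S_y$ be a product of geometric points covering $\partial_y$.
It has a continuation $c_T$ by Lemma~\ref{Lem:Montel}. Choose $\lambda$ as in
Lemma~\ref{Lem:Functional}. We have $M_{T,K_p}=T\times_yM_{y,K_p}$. If
$U\subseteq M_{y,K_p}$ is the product of an annulus with an affinoid in
$M_{b,K_p}$, then
\[
  \OO(T\times_yU)=\Ainf(T)\mathbin{\hat\otimes}_\Lambda\OO(U).
\]
So $\lambda\otimes1$ defines an $\OO(U)$-linear map to $\OO(U)$, functorial in $U$.
These maps glue to a map from sections of $\Omega^m$ on $M_{T,K_p}$ to sections on
$M_{y,K_p}$, which commutes with change of level and with $G(\qp)$. Put
\[
  c_x(f)=(\lambda\otimes1)(c_T(f)).
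\]

The jets of $c_x(f)$ are obtained by applying $\lambda$ to the $j_n(f)|_T$. On
$S_y$ the sheaf $J_n^m$ is a direct sum of sheaves $\Bdr/\xi^r$, so these jets are
the $j_n(f)(x)$. To check the bound, let $w$ be a geometric point of $M_y$ with
untilted field $C''$. The ring $\OO^+$ of the affinoid perfectoid space
$T\times_yw$ is almost $\Ainf(T)\mathbin{\hat\otimes}_\Lambda\mathcal{O}_{C''}$,
which $\lambda\otimes1$ maps to $\mathcal{O}_{C''}$. Hence
$\|c_x(f)(w)\|\le\sup\|c_T(f)\|$, and $c_x$ is a continuation at $x$.

Finally, the product of all points of $S$, of all ranks, is a v-cover. It has a
continuation by Lemma~\ref{Lem:Montel}, and we conclude by descent.
\end{proof}

\begin{theorem}\label{Thm:Extension}
The map $\Theta^\bas$ extends uniquely to a uniformization $\Theta$ of $S$. If a
$G(\qp)$-stable subsheaf $\mathcal{Z}\subseteq S$ is the preimage of a closed union
of Baily--Borel strata, then $\Theta$ maps $\mathcal{Z}\times_B\Fl$ into
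$\mathcal{Z}$.
\end{theorem}

\begin{proof}
Proposition~\ref{Prop:Continuation} gives a homomorphism of graded algebras
\[
  c\colon\bigoplus_m\mathcal{A}_m\to\bigoplus_mH^0(S\times_B\Fl,\pr_2^*\LL^m),
\]
which over $S^\bas$ is pullback along $\Theta^\bas$. By \ref{Par:Local},
Corollary~\ref{Cor:Density} applies to the first projections of $\Fl\times_B\Fl$,
of $\Fl\times_B\Fl_C$ and of $\Fl\times_B\Fl\times_B\Fl$.

Let $(s_j)$ be a basis of $H^0(\Fl_C,\LL)$, and choose $f_j$ and $q$ as in
Proposition~\ref{Prop:Affinoid}(1). For some $r<1$, the inequalities
$\|c(f_j)-\pr_2^*s_j^q\|\le r$ hold over $S^\bas$, and hence everywhere. So the
$c(f_j)$ have no common zero. Since
$X_K^*=\operatorname{Proj}\bigoplus_mH^0(X_K^*,\omega^m)$, we obtain compatible
maps to $X_K^*$ for all small $K_p$. Their limit is a map
$\Theta\colon S\times_B\Fl\to S$ extending $\Theta^\bas$, and it comes with an
isomorphism $\Theta^*\omega^q\cong\pr_2^*\LL^q$.

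For $s\in H^0(\Fl_C,\LL^q)$, the section $\Theta^*\pi^*s-\pr_2^*s$ of
$\pr_2^*\LL^q$ vanishes over $S^\bas$, and hence everywhere. This gives
$\pi\circ\Theta=\pr_2$. The other axioms, the uniqueness of $\Theta$ and the
equalities $\Theta^*f=c(f)$ now follow from Corollary~\ref{Cor:Density}.

The forms vanishing on $\mathcal{Z}$ form a $G(\qp)$-stable set, and they cut out
$\mathcal{Z}$. At a geometric point $x$ of $\mathcal{Z}$ all their jets vanish, by
Lemma~\ref{Lem:JetsVanish}. By Lemma~\ref{Lem:Identity} their continuations at $x$
are zero. So $\Theta$ maps $M_x$ into $\mathcal{Z}$.
\end{proof}

\section{Uniformization of the basic locus}\label{Sec:Basic}

In this section $G$ is quasi-split. We show that $S^\bas$ has a uniformization
after a finite extension of $L$.

\paragraph\label{Par:BasicSetup}
Let $b$ be basic, put $J=\Aut(\EE_b)=G_b(\qp)$, and drop $b$ from the notation
$M_b$, $Z_b$, $\FF_b$. Put
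\[
  P=S\times_\Fl M,\qquad N=P/G(\qp).
\]
The proper map $P\to M$ descends to a proper $J$-equivariant map
$z\colon N\to Z$. The maps $P/K_p\to N$ are \'etale and surjective.

By Proposition~\ref{Prop:Period}, the image $X_K^\bas$ of $S^\bas$ is open in
$X_K$. Let $\Delta_K$ be the closure in $G(\qp)$ of the group of rational central
elements of $K$. Then $S^\bas\to X_K^\bas$ is a $K_p/\Delta_K$-torsor. The actions
of the center of $G(\qp)$ on $M$ through $G(\qp)$ and through $J$ agree up to
inversion. It follows that
\[
  P/K_p\to X_K^\bas
\]
is a torsor under the $p$-adic Lie group $\bar J=J/\Delta_K$. We fix a smooth
model of $\FF$ over $\mathcal{O}_L$, coming from a split model of $G_L$.

\begin{lemma}\label{Lem:SimplyConnected}
Let $N'\to Z_C$ be a map of v-sheaves whose restriction to each quasi-compact
open subset is a cofiltered limit of finite \'etale covers. Then
$N'\cong I\times Z_C$ for a profinite set $I$.
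\end{lemma}

\begin{proof}
Suppose that $C'$ has value group $\mathbb{R}_{>0}$. The Gauss points of the closed
balls in an open cell $\mathbb{A}^d\subseteq\FF_{C'}$ form a dense subset, and they
can be joined to each other by increasing the radius. So a wide open subset of
$\FF_{C'}$ that contains all points with $\tr=d$ is connected. By
Lemma~\ref{Lem:Dimension}(2), the intersection of $Z_C$ with any nonempty Zariski
open subset is connected.

Let $z_0\in Z(C)$, and let $B_0$ be a Borel subgroup fixing $z_0$. Choose a regular
cocharacter $\tau$ of $B_0$, a Zariski open dense subset $V\subseteq\FF_C$ and a
point $z_\infty$ in the open $B_0$-orbit, such that $(w,t)\mapsto\tau(t)w$ extends
to a map $V\times\mathbb{P}^1\to\FF_C$ sending $t=0$ to $z_0$ and $t=\infty$ to
$z_\infty$. Here $V$ is the intersection of two opposite open cells. Let
$A\subseteq B_0$ be a unipotent subgroup acting simply transitively on
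$B_0z_\infty$. Define the wide open subset
\[
  W=\{(a,w)\in A\times V:\text{the curve }t\mapsto a\tau(t)w
  \text{ maps }\mathbb{P}^1\text{ into }Z\}.
\]
The curve attached to $(a,w)$ joins $z_0$ to $az_\infty$. Let
$\epsilon\colon W\to Z^0=Z_C\cap Az_\infty$ be the smooth map sending $(a,w)$ to
$az_\infty$.

We claim that the geometric fibers of $\epsilon$ are nonempty and connected. Fix
$a\in A(C')$ with $az_\infty\in Z$, and let $w\in V_{C'}$ satisfy $\tr(w)=d$. If
$w'=a\tau(t)w$ with $t\ne0,\infty$, then $w$ is determined by $w'$ and $t$, so
$\tr(w')\ge d-1$. By Lemma~\ref{Lem:Dimension}(2) the point $w'$ is admissible.
Thus the fiber contains all such $w$, and the claim follows from the first
paragraph.

Every finite \'etale cover of a relative projective line in characteristic zero
comes from the base. Applying this to the pullback of $N'$ to
$W\times\mathbb{P}^1$, we get a canonical isomorphism
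$\epsilon^*N'\cong N'_{z_0}\times W$. By the claim it descends to a trivialization
of $N'$ over $Z^0$.

Since $Z(C)$ is Zariski dense, finitely many of the subsets $Z^0$, for varying
$B_0$, cover $Z_C$. Their pairwise intersections are connected, and they have a
common point. If we normalize the trivializations at that point, they glue.
\end{proof}

To apply this to $N$, we need a local description.

\begin{lemma}\label{Lem:Charts}
The v-sheaf $N$ is covered by the images of \'etale maps
$\tilde U=\Spd R_\infty[1/p]\to N$ with the following properties.
\begin{enumerate}
\item The ring $R_\infty$ is the $p$-adic completion of a Galois tower of finite
\'etale algebras $R_i$ over a strictly semistable formal algebra $R$, defined over
the integers of a finite extension of $L$. The Galois group is an open subgroup
of $\bar J$, and $\tilde U\to N$ is equivariant.
\item The map $z$ sends $\tilde U$ into the generic fiber of an open cell of the
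model of $\FF$, and its coordinates $z_1,\dots,z_d$ lie in $R_\infty$.
\item There are \'etale coordinates $t_1,\dots,t_d$ on $R[1/p]$, and the matrix
$(\partial z_a/\partial t_{a'})$ is invertible over $R_\infty[1/p]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H\subseteq\bar J$ be a torsion-free compact open subgroup acting trivially on
the special fiber of the model of $\FF$. The quotient $(P/K_p)/H$ is a rigid space,
\'etale over $X_K^\bas$, and is covered by open subsets over which $z$ lands in a
single cell. By Hartl's theorem \cite{Har03}, a smooth rigid space over $L$ is
\'etale locally the generic fiber of a strictly semistable formal scheme over a
finite extension. So we may work over an affinoid $U=\Spa R[1/p]$ with \'etale
coordinates, and let $\tilde U\to U$ be the induced $H$-torsor.

Let $\mathbb{L}$ be the local system on $U$ attached to $\tilde U$ and the adjoint
representation of $G_b^{\mathrm{ad}}$. As $b$ is basic, the bundle on the curve
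attached to $\mathfrak{g}$ is $\mathbb{L}\otimes\OO$. Hence
\begin{equation}\label{Eq:UnitRoot}
  \mathbb{L}\otimes\Bdr=\mathbb{M}_0,\qquad
  \mathbb{L}\otimes\hat{\OO}=\mathfrak{g}_\dR\otimes\hat{\OO}.
\end{equation}
In particular $\mathbb{L}$ is $\mathbb{C}_p$-admissible at each Shilov point of $U$,
where the residue field is complete and discretely valued. Ohkubo's extension of
Sen's theorem \cite[Section~2]{Ohk13} says that inertia then acts on $\mathbb{L}$
through a finite quotient.

To account for the center, let $\mathsf{T}=\mathsf{G}/\mathsf{G}^{\mathrm{der}}$ and
let $K_T$ be the image of $K$. The map
\[
  \bar J\to G_b^{\mathrm{ad}}(\qp)\times T(\qp)/\Delta_{K_T}
\]
has finite kernel. Indeed, the center of $\mathsf{G}$ is isogenous to $\mathsf{T}$,
and isogenies preserve arithmetic subgroups up to finite index. The torsor for the
second factor is pulled back from the zero-dimensional Shimura variety of
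$\mathsf{T}$. By \cite{DvHKZ26}, the Igusa stack of $\mathsf{T}$ over $k$ is the
quotient of a profinite set by $T(\qp)$. So the analogue of $P/K_p$ for $\mathsf{T}$
is the product of a profinite set with a space \'etale over $L$, and this torsor has
finite monodromy.

Therefore inertia at the Shilov points of $U$ has finite image in $H$, and this
image is trivial. As $R$ is regular, purity of the branch locus extends
$\tilde U\to U$ to a tower of finite \'etale $R$-algebras. This proves (1).

Galois descent modulo powers of $p$, applied to a stable lattice, shows that
$\mathbb{L}(\tilde U)\otimes R_\infty[1/p]$ descends to a vector bundle on $U$. By
\eqref{Eq:UnitRoot} and \cite[Corollary~6.19]{Sch13}, this bundle is
$\mathfrak{g}_\dR$. So a basis of $\mathbb{L}(\tilde U)$ trivializes
$\mathfrak{g}_\dR$ over $R_\infty[1/p]$. The map $z$ records the Hodge filtration in
this basis, which gives (2).

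Derivations of $R$ extend uniquely to $R_\infty$. We claim that the basis is
horizontal. Its connection form is $H$-equivariant, so it descends to $U$ and may
be tested on small polydiscs around classical points. The tower splits over such a
polydisc. There the basis vectors are sections of
$\mathbb{M}_0=(\mathfrak{g}_\dR\otimes\OB_\dR^+)^{\nabla=0}$, and hence are horizontal
sections of $\mathfrak{g}_\dR$, again by \cite[Corollary~6.19]{Sch13}. It follows
that the derivative of $z$ is the Kodaira--Spencer map, which proves (3).
\end{proof}

\begin{proposition}\label{Prop:Cover}
For every quasi-compact open subset $V\subseteq Z$, the map $N_V\to V$ is a
cofiltered limit of finite \'etale covers. The fiber of $N$ over a classical point
becomes constant after a finite extension of its residue field.
\end{proposition}

\begin{proof}
Cover $N_V$ by finitely many charts $\tilde U$ as in Lemma~\ref{Lem:Charts}. For
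large $c$, Taylor expansion in the coordinates $t$ is a homomorphism
$R\to R\langle X/p^c\rangle$ congruent to the inclusion modulo $p$. By \'etaleness
it extends uniquely to $R_\infty$. The inverse function theorem over the Banach
algebra $R_\infty[1/p]$ now gives, for large $n$, a map
\[
  \ell\colon\tilde U\times\{X\in\mathbb{A}^d:|X|\le|p|^n\}\to\tilde U,\qquad
  \ell(a,0)=a,\quad z(\ell(a,X))=z(a)+X.
\]
Fix one $n$ that works for all the charts. By a \textit{ball} we mean the polydisc
of points of $\FF$ that are congruent modulo $p^n$ to a given geometric point. We
take $n$ so large that $V$ is a union of balls. Through each geometric point $a$ of
$N_V$ there is then a section of $z$ over the ball around $z(a)$.

Choose $z'\in R_i^d$ very close to $z$. Its Jacobian matrix is invertible with the
same bounds, so $z'\colon\Spa R_i[1/p]\to\FF$ is \'etale. The map
\[
  \alpha\colon\tilde U\to\tilde U,\qquad\alpha(a)=\ell(a,z'(a)-z(a))
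\]
satisfies $z\circ\alpha=z'$. It is an automorphism: exchanging $z$ and $z'$ gives
its inverse, by the uniqueness in the inverse function theorem. Thus
$z\colon\tilde U\to Z$ is isomorphic to a pro-finite \'etale cover followed by an
\'etale map. This proves the second assertion, since $k$ is algebraically closed
and so the tower splits over every classical point of $\Spa R_i[1/p]$.

It also follows that two sections of $N$ over a ball agree if they agree at one
point. Indeed, their equalizer is closed because $z$ is separated, and it is open,
as one sees by lifting both sections locally to a chart. We call these sections
\textit{leaves}. Each geometric point of $N_V$ lies on exactly one leaf, and $a$ and
$\alpha(a)$ lie on the same leaf.

Let $H\subseteq J$ be a compact open subgroup that acts trivially on the model of
$\FF$ modulo $p^n$, maps into the Galois groups of all the charts, and fixes all the
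$z'$. It preserves each ball and permutes the leaves. For $h\in H$, let $h*a$ be the
point over $z(a)$ on the leaf through $ha$. In a chart we have
\[
  h*a=\ell(ha,z(a)-z(ha)),
\]
so this rule descends to an action of $H$ on the v-sheaf $N_V$ over $V$. Moreover
$h*\alpha(a)=\alpha(ha)$, since both points lie over $z'(a)$ on the leaf through
$ha$. Hence $\alpha$ identifies the quotient of $\tilde U$ by the new action with the
rigid space $\tilde U/H$, which is \'etale over $\FF$ via $z'$.

Consider the orbit relation of the new action in $N_V\times_VN_V$. It is closed,
because $H\times N_V$ is proper over $V$. It is open, because it is the union of the
images of the open subsheaves $\tilde U\times_{\tilde U/H}\tilde U$ of
$\tilde U\times_{z',\FF,z'}\tilde U$, restricted to $V$. The quotient $Q_H$ of $N_V$
by this relation thus has open and closed diagonal over $V$, and is covered by
spaces \'etale over $V$. So $Q_H\to V$ is separated and \'etale. It is proper because
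$N_V\to V$ is, and therefore finite \'etale. Finally, $N_V\to\varprojlim_HQ_H$ is
proper and bijective on geometric points, hence an isomorphism.
\end{proof}

\begin{theorem}\label{Thm:Basic}
If $G$ is quasi-split, then $S^\bas$ has a uniformization after a finite extension
of $L$.
\end{theorem}

\begin{proof}
By Proposition~\ref{Prop:Cover} and Lemma~\ref{Lem:SimplyConnected}, we have
$N_C\cong I\times Z_C$ with $I=\pi_0(N_C)$. The groups $J$ and $\Gal(C/L)$ act
diagonally. Looking at the fiber over a classical point, we see that an open
subgroup of $\Gal(C/L)$ acts trivially on $I$. After enlarging $L$ we get
$N\cong I\times Z$. So $P\cong I\times M$, with $G(\qp)$ acting only on $M$. Dividing
by $J$ gives a $G(\qp)$-equivariant isomorphism
\[
  S^\bas\cong[I/J]\times_B\Fl
\]
over $\Fl$, where $[I/J]$ maps to the basic stratum $[\Spd k/J]\subseteq B$. The
associated descent datum is a uniformization.
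\end{proof}

\section{Existence and functoriality of Igusa stacks}\label{Sec:Main}

We now return to $E$ and let $K^p$ vary. By its uniqueness, the map $\pi$ of
Proposition~\ref{Prop:Period} descends to $\Sh^*_{K^p}\to\Gr$ and is compatible
with the Hecke action and with morphisms of Shimura data.

\paragraph\label{Par:Weil}
Suppose that for each $K^p$ there is an $L$ over which $S^\bas$ has a
uniformization. Extend it by Theorem~\ref{Thm:Extension} and change the base to get
\[
  \Theta_C\colon S_C\times_B\Fl_C\to S_C .
\]
By Proposition~\ref{Prop:Rigidity}(2) and Corollary~\ref{Cor:Density}(2), this map
does not depend on any choice, and it commutes with change of $K^p$ and with
$\mathsf{G}(\afp)$. By transport of structure, it also commutes with the diagonal
action of $\Gal(\bar E/E)$.

For $w$ in the Weil group $W_E$, let $\rho_w$ be the action of $w$ on $S_C$ or on
$\Fl_C$, composed with the power of $\phi$ that makes it $k$-linear. Since $\phi$
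is canonically the identity on $\Bun_G$, the map $\rho_w$ lies over $B$. So we may
put
\[
  \alpha_w(x)=\Theta_C(\rho_wx,\pi x).
\]
This is an endomorphism of the tower $(S_C)_{K^p}$ over $\Fl_C$ that commutes with
$\mathsf{G}(\af)$. Note that if $\Theta_C$ comes from a uniformization over $E$ on
some subsheaf, then $\alpha_w$ is the identity there, by the axioms
$\Theta(\phi x,y)=\Theta(x,y)$ and $\Theta(x,\pi x)=x$.

\begin{lemma}\label{Lem:Descent}
In the situation of \ref{Par:Weil}, assume that each $\alpha_w$ fixes some $C$-point
of $\varprojlim_{K^p}\Sh_{K^p}$. Then the maps $\Theta_C$ come from uniformizations
of the $\Sh^*_{K^p}$ over $E$, compatibly with $\mathsf{G}(\afp)$.
\end{lemma}

\begin{proof}
The map $\alpha_w$ descends to an endomorphism of each diamond $X^*_{K,C}$ over $C$.
This endomorphism is algebraic, by normality \cite[Proposition~10.2.3]{SW20} and
GAGA. It fixes a $\mathsf{G}(\af)$-orbit pointwise, and such orbits are Zariski
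dense. Hence $\alpha_w$ is the identity, and
\begin{equation}\label{Eq:Weil}
  \Theta_C(\rho_wx,y)=\Theta_C(\alpha_w(x),y)=\Theta_C(x,y).
\end{equation}

Denote images over $E$ by a bar. Consider the v-cover
\[
  \coprod_{n\in\mathbb{Z}}S_C\times_B\Fl_C\to\Sh^*_{K^p}\times_{\Bun_G}\Gr,\qquad
  (n,x,y)\mapsto(\phi^n\bar x,\bar y).
\]
We claim that $\overline{\Theta_C(x,y)}$ is constant on its geometric fibers. Let
$(n,x,y)$ and $(n',x',y')$ have the same image. By Galois equivariance we may assume
that $y=y'$. Then $x$ and $x'$ have the same $k$-structure and differ by a Galois
element and a power of $\phi$. So $x'=\rho_wx$ for some $w\in W_E$, and the claim
follows from \eqref{Eq:Weil}.

We obtain a map $\Theta$ over $E$ with $\Theta(\phi x,y)=\Theta(x,y)$. Like every map
of v-sheaves it commutes with the absolute Frobenius, so
$\Theta(x,\phi y)=\phi\Theta(x,y)$. These two identities reduce the remaining axioms
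to those of $\Theta_C$.
\end{proof}

\begin{theorem}\label{Thm:Uniformization}
For every Shimura datum, the $\Sh^*_{K^p}$ have uniformizations over $E$ that are
compatible with change of $K^p$ and with $\mathsf{G}(\afp)$.
\end{theorem}

\begin{proof}
Assume first that $G$ is quasi-split, so that Theorem~\ref{Thm:Basic} puts us in the
situation of \ref{Par:Weil}. Let $T_p$ be a maximal torus of a Borel subgroup of $G$.
The dominant member $\mu_p$ of $\{\mu\}$ has field of definition $E$. By weak
approximation on the variety of maximal tori, there is a maximal torus
$\mathsf{T}\subseteq\mathsf{G}$ such that
\begin{itemize}
\item $\mathsf{T}_{\qp}$ is $G(\qp)$-conjugate to $T_p$,
\item some $h\in\mathsf{X}$ factors through $\mathsf{T}_{\mathbb{R}}$,
\item the image of $\Gal(\bar{\mathbb{Q}}/\mathsf{E})$ in $\Aut(X_*(\mathsf{T}))$
contains the Weyl group.
\end{itemize}
For the last condition, one prescribes Frobenius elements in all conjugacy classes
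of the Weyl group, at auxiliary primes that split $\mathsf{E}$ and $\mathsf{G}$. It
implies that $\Gal(\bar{\mathbb{Q}}/\mathsf{E})$ is transitive on the Weyl orbit of
$\mu_h$. So $\mu_h$ becomes $\mu_p$ under a suitable extension of $v$, and the local
reflex field of $(\mathsf{T},\{h\})$ at that place is $E$.

By Theorem~\ref{Thm:Known}, the Shimura variety of $(\mathsf{T},\{h\})$ has a
uniformization over $E$. By Proposition~\ref{Prop:Rigidity}(2), its map to $S$
commutes with the uniformizations. Hence every $\alpha_w$ fixes its image, and
Lemma~\ref{Lem:Descent} applies.

For general $G$ we enlarge the group, as in Borovoi's and Milne's work on canonical
models. Choose a totally real field $\mathsf{F}$ such that $\mathsf{G}$ is
quasi-split at all places of $\mathsf{F}$ above $p$. The diagonal map to
$\mathsf{G}'=\operatorname{Res}_{\mathsf{F}/\mathbb{Q}}\mathsf{G}_{\mathsf{F}}$ is an
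embedding of Shimura data, and $G'$ is quasi-split. The uniformizations just
constructed for $\mathsf{G}'$ preserve the boundary by Theorem~\ref{Thm:Extension}.
Being descent data, they also preserve its complement. In the limit over $K'^p$ they
define an Igusa stack for the open Shimura variety of $\mathsf{G}'$.

By Kim's theorem on subdata \cite[Theorem~11.4]{Kim25}, the open Shimura variety of
$\mathsf{G}$ has an Igusa stack as well. Its uniformization is
$\mathsf{G}(\afp)$-equivariant, so it descends to a uniformization of each
$\Sh_{K^p}$ over $E$. Restricting to the basic locus puts us in the situation of
\ref{Par:Weil}. On the interior, $\Theta_C$ agrees with the given uniformization by
Proposition~\ref{Prop:Rigidity}(2), so the $\alpha_w$ are the identity there. We
conclude by Lemma~\ref{Lem:Descent}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main:Existence}, \ref{Main:Functoriality} and
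\ref{Main:Strata}]
Theorem~\ref{Thm:Uniformization} and \ref{Par:Uniformization} give the stacks
$\Igs^*_{K^p}$ and the Hecke action. Properness can be checked on the v-cover
$\Gr\to\Bun_{G,\{\mu^{-1}\}}$, where it is part of Proposition~\ref{Prop:Period}.

Let $\iota$ be as in Theorem~\ref{Main:Functoriality}, and let $\Theta$ and $\Theta'$
be any uniformizations over $E$ and $E'$ of its source and target. After base change
to $L$, the maps $\iota\circ\Theta$ and $\Theta'\circ(\iota\times i)$ agree on
$S^\bas\times_B\Fl$ by Proposition~\ref{Prop:Rigidity}(2). By
Corollary~\ref{Cor:Density}(2) they agree on $S\times_B\Fl$. Both are invariant under
$\phi\times\mathrm{id}$, and the translates of $S\times_B\Fl$ cover
$\Sh^*_{K^p}\times_{\Bun_G}\Gr$. So they agree everywhere, and
Theorem~\ref{Main:Functoriality} follows from \ref{Par:Uniformization}. The case in
which $\iota$ is the identity gives the uniqueness in Theorem~\ref{Main:Existence}.

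Finally, a subsheaf $\mathcal{Z}$ as in Theorem~\ref{Main:Strata} is preserved by
$\Theta$, by Theorem~\ref{Thm:Extension} and invariance under
$\phi\times\mathrm{id}$. It therefore descends to a closed substack of
$\Igs^*_{K^p}$.
\end{proof}

\end{document}
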